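\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Hil}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\bL}{\mathbf L}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

\title{Conformal anomaly and entanglement entropy\\ in the 2D critical three-state Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study partition functions of the critical random-cluster model on the square lattice, in the plane and on flat cones. For cluster weight $1\le q<4$, we prove that the partition function of a rectilinear polygon is given, up to local terms, by $(\det\Delta)^{-c/2}$, with the logarithmic corner terms predicted by Cardy and Peschel. For $q=3$, we extend this formula to polygons with a conical point. As a consequence, the R\'enyi entropies of integer order $n\ge2$ of $\ell$ consecutive sites in the critical three-state Potts quantum chain grow like $\frac c6(1+\frac1n)\log\ell$ with $c=\frac45$, as predicted by Calabrese and Cardy. The only conformal invariance of the lattice model that we use is the recently obtained convergence of planar Dobrushin interfaces to SLE.
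\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and motivation}

The critical random-cluster (FK) model with cluster weight $q\in[1,4]$ is expected to be described by a conformal field theory (CFT) with central charge
\[
c=\frac{(6-\kappa)(3\kappa-8)}{2\kappa},\qquad \kappa=\frac{4\pi}{\arccos(-\sqrt q/2)} .
\]
The three-state Potts model corresponds to $q=3$, $\kappa=24/5$ and $c=4/5$. Camia and Feng \cite{CF} proposed to recover this CFT from the geometry of clusters and interfaces, with the Potts model as the eventual target. They carried out the first step for $q=2$, by proving that connection probabilities have conformally covariant scaling limits. At the time, convergence of square-lattice FK interfaces to SLE was known only for $q=2$ \cite{CDHKS}. It has since been obtained for $1\le q<4$ in the preprint \cite{OAI}.

The number $c$, which labels the CFT, does not appear in the covariance rule for connection probabilities. It governs the partition function, by which probabilities are divided. This dependence is called the \emph{conformal anomaly}, and it leads to two well-known predictions. According to Cardy and Peschel \cite{CP}, each corner or conical point contributes to the free energy a logarithmic term proportional to $c$. According to Calabrese and Cardy \cite{CC}, building on \cite{HLW}, the R\'enyi entanglement entropy of an interval of length $\ell$ in a critical quantum chain is asymptotic to $\frac c6(1+\frac1n)\log\ell$. The second prediction is the standard way of measuring $c$ in quantum many-body systems.

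Rigorous results on these predictions have relied on determinantal structure. Expansions of Cardy--Peschel type are known for discrete Laplacians \cite{Ken,IK}, and logarithmic entanglement asymptotics are known for free-fermion chains \cite{JK,KM}. Random-cluster methods have been used to bound entanglement away from criticality \cite{GOS}. To our knowledge, the Calabrese--Cardy formula has not been proved for any chain that cannot be reduced to free fermions.

We prove the Cardy--Peschel formula in planar polygons for all $1\le q<4$ (Theorem~\ref{thm:planar}). For $q=3$, we prove it on cones (Theorem~\ref{thm:cone}) and deduce the Calabrese--Cardy formula for all integer $n\geq2$ (Theorem~\ref{thm:entropy}). All three results use the interface convergence of \cite{OAI}, which we take as an input.

The main difficulty is that R\'enyi entropies are partition functions of branched covers, whereas \cite{OAI} concerns planar domains. We do not prove convergence of interfaces on a cover. Instead, we cut planar pieces off the cone along straight lines. Reflection positivity places each piece in the vacuum module of the Virasoro algebra, which produces a meromorphic stress-energy tensor on the cone. Since the module is rational for $c=4/5$, the exponent of the cone lies in a discrete set. Convexity in the cone angle then selects the predicted value.

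Several ingredients come from earlier work. That positivity forces a discrete set of exponents is the idea of Friedan, Qiu and Shenker \cite{FQS}. Boundary deformations were linked to the Virasoro algebra in \cite{FW,BB}, and the resulting states were compared with lattice states in \cite{BDJS}. Virasoro actions on SLE loops in the continuum are developed in \cite{BJ,GQW,JSW}. Corner transfer matrices are due to Baxter \cite{Bax}. The rigidity that we find on cones is analogous to the uniqueness of thermal states of rational conformal nets \cite{CLTW}.

\subsection{Random-cluster model}

For a finite graph $G$, let
\[
Z(G)=\sum_{\omega\subseteq E(G)}q^{|\omega|/2+\mathrm{cl}(\omega)},
\]
where $\mathrm{cl}(\omega)$ is the number of connected components of $(V(G),\omega)$. The normalized weights define the critical FK measure. For integer $q$, $Z(G)$ is also the partition function of the Potts model with edge weights $1+\sqrt q\,\mathbf 1\{\sigma_u=\sigma_v\}$.

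A \emph{polygon} is a Jordan domain $D$ bounded by finitely many horizontal and vertical segments. It is \emph{dyadic} if its corners have dyadic rational coordinates. We write $\#_+(D)$ and $\#_-(D)$ for its numbers of convex and reflex corners, and $\det\Delta_D$ for the zeta-regularized determinant of its Dirichlet Laplacian.

Throughout, $N$ tends to infinity along powers of $2$. For dyadic $D$, we view $ND$ as a subgraph of $\Z^2$ with wired boundary conditions: the boundary edges are deleted and the boundary vertices are identified. For integer $q$, $Z(ND)$ is thus $q$ times the Potts partition function with all boundary spins fixed to one color.

\subsection{Partition functions of planar polygons}

\begin{theorem}\label{thm:planar}
Let $1\le q<4$. There are constants $f_b,f_s$ and sequences $\gamma_\pm(N)$, satisfying
\begin{equation}\label{eq:gamma}
\gamma_+(2N)-\gamma_+(N)\to\frac{c}{16}\log2,\qquad \gamma_-(2N)-\gamma_-(N)\to-\frac{5c}{144}\log 2,
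\end{equation}
such that, for every dyadic polygon $D$,
\[
\log Z(ND)=\Phi_N(D)-\frac c2\log\det\Delta_D+o(1),
\]
where $\Phi_N(D):=f_bN^2|D|+f_sN|\partial D|+\#_+(D)\gamma_+(N)+\#_-(D)\gamma_-(N)$.
\end{theorem}

By \eqref{eq:gamma}, a corner of angle $\theta$ contributes $\frac{c}{24}(\frac\pi\theta-\frac\theta\pi)\log N+o(\log N)$, as predicted in \cite{CP}. For rectangles, the determinant gives the dependence on the aspect ratio predicted in \cite{KV}.

\subsection{Conical points and entanglement entropy}

For $k\ge3$, glue $k$ quadrants cyclically along rays $r_1,\dots,r_k$. This gives a flat cone of angle $k\pi/2$ with tip $o$, and a lattice in which $o$ has degree $k$. A polygon on the cone is \emph{admissible} if it contains $o$ and its boundary meets each ray at exactly one point, which is not a corner. The basic example is the union $D_k$ of the $k$ unit squares around $o$.

\begin{theorem}\label{thm:cone}
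Let $q=3$ and $k\ge3$. There is a sequence
\[
\gamma^{(k)}(N)=-\frac c{12}\Big(\frac k4-\frac4k\Big)\log N+o(\log N)
\]
such that, for every admissible dyadic polygon $D$ on the cone of angle $k\pi/2$,
\[
\log Z(ND)=\Phi_N(D)+\gamma^{(k)}(N)-\frac c2\log\det\Delta_D+o(1).
\]
\end{theorem}

The critical three-state Potts chain with $\mathsf N$ sites and periodic boundary conditions is the Hamiltonian
\[
H=-\sum_{j\in\Z/\mathsf N\Z}\big(3\,\mathbf 1\{\sigma_j=\sigma_{j+1}\}+J_j\big)\quad\text{on }(\mathbb C^3)^{\otimes \mathsf N},
\]
where $J_j$ is the $3\times3$ all-ones matrix acting on site $j$. Its ground state is unique by the Perron--Frobenius theorem. Let $\rho_{\ell,\mathsf N}$ be the reduced density matrix of the ground state on $\ell$ consecutive sites.

\begin{theorem}\label{thm:entropy}
For every integer $n\ge2$, as $\ell\to\infty$, uniformly in $\mathsf N\ge2\ell$,
\[
\frac1{1-n}\log\Tr\rho_{\ell,\mathsf N}^{\,n}=\frac c6\Big(1+\frac1n\Big)\log\ell+o(\log\ell),\qquad c=\frac45 .
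\]
\end{theorem}

For instance, the purity $\Tr\rho_{\ell,\mathsf N}^2$ equals $\ell^{-1/5+o(1)}$.

\subsection{Organization of the rest of the paper and outlook}

Section~\ref{sec:pre} states the known results that we use and adapts them to our setting. Theorems~\ref{thm:planar}, \ref{thm:cone} and~\ref{thm:entropy} are proved in Sections~\ref{sec:planar}, \ref{sec:cone} and~\ref{sec:entropy}, respectively.

Three questions remain open. We do not obtain the von Neumann entropy ($n=1$), which is not the partition function of a cover. Improving the errors $o(\log\ell)$ and $o(\log N)$ would require a rate of convergence. Finally, Theorem~\ref{thm:cone} should hold for all $q<4$, but our proof uses positivity and rationality, which fail for generic $q$.

\section{Preliminaries}\label{sec:pre}

If $D'\subseteq D$ are polygons, we call $A=\overline{D\setminus D'}$ a \emph{hull} of $D$, and we write $D'=D\setminus A$. In proofs we abbreviate $Z(ND)$ to $Z(D)$. Let $\phi_D(A)$ be the probability, in $ND$, that all edges which are not interior edges of $N(D\setminus A)$ are open. If there are $e(A)$ such edges, then
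\begin{equation}\label{eq:open}
\phi_D(A)=q^{e(A)/2}\,Z(D\setminus A)/Z(D).
\end{equation}
By the FKG inequality, $\phi_D(A)$ increases when $D$ is made smaller away from $A$.

\subsection{Conformal invariance of interfaces}

Let $m_D(A,B)$ be the mass, under the Brownian loop measure in $D$ \cite{LW}, of the loops that hit both $A$ and $B$. It is conformally invariant.

\begin{theorem}[{\cite[Theorem 1.1(i)]{OAI}}]\label{thm:SLE}
Let $1\le q<4$, and let $a,b$ be distinct dyadic boundary points of a dyadic polygon $D$. Consider the FK model on $ND$, wired on one arc between $Na$ and $Nb$ and free on the other. Its interface, rescaled by $1/N$, converges in law to chordal $\SLE_\kappa$ in $(D;a,b)$, for the uniform metric on curves modulo reparametrization.
\end{theorem}

\begin{theorem}[\cite{LSW,Zhan,TY}]\label{thm:restriction}
Let $\kappa<8$, and let $A$ be a hull of $D$ that avoids $a$ and $b$. On the set of curves $\eta$ disjoint from $A$, $\SLE_\kappa$ in $D\setminus A$ has density $\lambda\exp(\frac c2m_D(\eta,A))$ with respect to $\SLE_\kappa$ in $D$, where $\lambda>0$ does not depend on $\eta$. Moreover, $\SLE_\kappa$ stays in any given neighborhood of a simple crosscut from $a$ to $b$ with positive probability.
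\end{theorem}

\subsection{Crossing estimates and locality}

For $1\le q<4$, a rectangle of bounded aspect ratio is crossed by an open path with probability bounded below, uniformly in its size and in the boundary conditions \cite{DST}. We refer to this as RSW. It applies in every planar part of a cone or cover, and it remains true when some edges are conditioned to be open.

\begin{lemma}\label{lem:local}
Consider the FK model on a subgraph $\Lambda$ of a square-tiled surface, possibly with some edges conditioned to be open and with part of its boundary wired. Let $\partial\Lambda$ be the remaining part of the boundary, and let $X$ be a set of edges. Suppose that an annulus, or a topological rectangle with two opposite sides on the wired boundary, separates $X$ from $\partial\Lambda$. Suppose also that it contains an open separating circuit or path with probability at least $p$, for all boundary conditions on $\partial \Lambda$. Then the probabilities that $X$ is open under any two boundary conditions on $\partial\Lambda$ differ by a factor of at most $1/p$.
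\end{lemma}
\begin{proof}
The probability is maximal when $\partial\Lambda$ is wired. Under any boundary condition, explore the separating circuit or path closest to $\partial\Lambda$. Given that it exists, the edges on the side of $X$ have wired boundary conditions. Hence $X$ is then open with conditional probability at least the maximal one.
\end{proof}

\subsection{Brownian loops and determinants}

For a polygon $D$ in the plane ($k=4$) or around the tip of a cone, the constant term of the heat trace is \cite{vdBS,Che}
\begin{equation}\label{eq:chi}
\chi(D)=\frac{\#_+(D)}{16}-\frac{5\,\#_-(D)}{144}-\frac1{12}\Big(\frac k4-\frac4k\Big),
\quad\text{and}\quad \det\Delta_{sD}=s^{-2\chi(D)}\det\Delta_D .
\end{equation}
Suppose that $D$ and $D'$ coincide on one side of a crosscut $I$, and that $A$ is a hull on that side, disjoint from $I$. The loops of duration $dt$ have mass $\Tr e^{-t\Delta}\,dt/t$, and the loops that hit $A$ but not $I$ are the same in both domains. Therefore (see \cite{Dub})
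\begin{equation}\label{eq:det}
\log\frac{\det\Delta_{D\setminus A}}{\det\Delta_D}-\log\frac{\det\Delta_{D'\setminus A}}{\det\Delta_{D'}}=m_D(A,I)-m_{D'}(A,I).
\end{equation}

We also need the first variation of the right-hand side. In the upper half-plane $\HH$, with coordinate $\zeta$, a hull is a compact set $A=\overline{A\cap\HH}$ such that $\HH\setminus A$ is simply connected. Let $g_A(\zeta)=\zeta+O(1/\zeta)$ be the conformal map from $\HH\setminus A$ onto $\HH$. We call hulls $F_\tau$, contained in a fixed compact subset of the unit disk $\DD$, a \emph{thin family with profile $\nu$} if, for large $\zeta$,
\[
g_{F_\tau}(\zeta)=\zeta+\tau\int\frac{\nu(dx)}{\zeta-x}+o(\tau)\qquad(\tau\downarrow0).
\]
Under a conformal map $f$ that is real on the real axis, the profile becomes $f_*(f'^2\nu)$. We use two examples, transported from a polygon by a conformal map $\zeta(z)$. Small squares of capacity $\tau$ at a boundary point $x$ have profile $\delta_x$. Pushing a side of the polygon inward by $\tau$ has profile $\pi^{-1}|\zeta'(z)|^2|dz|$ on that side, by Hadamard's variational formula.

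Let $\Sch$ denote the Schwarzian derivative with respect to $\zeta$. If $w$ and $w'$ map $D$ and $D'$ conformally onto $\HH$, the Schwarzian formula for the loop measure \cite{LW} gives
\begin{equation}\label{eq:LW}
m_D(F_\tau,I)-m_{D'}(F_\tau,I)=\frac\tau6\int(\Sch w-\Sch w')\,d\nu+o(\tau).
\end{equation}

\subsection{The Virasoro vacuum module}

In this subsection, $c=4/5$. Let $V=\bigoplus_{d\geq 0}V_d$ be the irreducible Virasoro module with highest weight $0$, generated by $\Omega$, and let $T(\zeta)=\sum_jL_j\zeta^{-j-2}$. The module has a positive definite inner product with $L_j^*=L_{-j}$ \cite{GKO}, which we take to be linear in the second argument. Let $\Hil$ be its completion. We have the energy bound $\|L_j\mathsf v\|\le\mathrm{const}\,(1+|j|)^{3/2}\|(1+L_0)\mathsf v\|$ \cite{GW}, and
\begin{equation}\label{eq:Tnorm}
\|T(\zeta)\Omega\|^2=\tfrac c2(1-|\zeta|^2)^{-4}\qquad(|\zeta|<1).
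\end{equation}

To a formal series $g(\zeta)=\zeta+\sum_{j\ge2}a_j\zeta^{1-j}$ there corresponds an operator $G_g=\exp(\sum_{j\ge2}b_jL_{-j})$, where $b_j+a_j$ is a polynomial in $a_2,\dots,a_{j-1}$ without constant or linear terms. It satisfies \cite{BB,FB}
\begin{equation}\label{eq:G}
T(\zeta)G_g=G_g\Big(g'(\zeta)^2T(g(\zeta))+\frac c{12}\Sch g(\zeta)\Big),\qquad G_{g_2\circ g_1}=G_{g_1}G_{g_2}.
\end{equation}
For a hull $A\subset\DD$, put $u_A=G_{g_A}\Omega$, and let $A^\dagger$ be the image of $A$ under $\zeta\mapsto1/\bar\zeta$.

\begin{proposition}\label{prop:coherent}
For hulls contained in $\DD$, the following hold.
\begin{enumerate}
\item[(a)] We have $u_A\in\Hil$, $u_{\lambda A}=\lambda^{L_0}u_A$ for $0<\lambda\leq 1$, and
\[
\langle u_A,u_B\rangle=\exp\big(\tfrac c2m_\HH(A,B^\dagger)\big).
\]
For hulls in a disk of radius $r_0<r<1$, the component of $u_A$ in $V_d$ is $O(r^d)$, uniformly in $A$, and $u_A$ is continuous under Carath\'eodory convergence. In particular, the series $T(\zeta)u_A$ converges in $\Hil$ for $r<|\zeta|<1$.
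\item[(b)] As $A$ ranges over the hulls in any neighborhood of $0$, the components of $u_A$ in $V_d$ span $V_d$.
\item[(c)] Let $F_\tau$ be a thin family with profile $\nu$. Suppose that $A=\emptyset$, or that $A$ lies in a disk around $0$ which is at positive distance from all the $F_\tau$. Then $\|u_{A\cup F_\tau}-u_A\|=O(\tau)$, and weakly in $\Hil$,
\[
\tau^{-1}(u_{A\cup F_\tau}-u_A)\longrightarrow-\int\Big(T(x)-\frac c{12}\Sch g_A(x)\Big)u_A\,\nu(dx).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The scaling rule follows from the homogeneity of $b_j$. The formula for $\langle u_{\lambda A},u_B\rangle$, as an identity of power series in $\lambda$, is the Virasoro Wick formula of \cite{BB}. There the loop mass appears as the Schwarzian integral of \cite{LW}. By \cite{Dub}, this mass equals $-\log\det(1-\Gamma_{\lambda A}\Gamma_B)$, where $\Gamma_A$ is the harmonic extension operator of $A$, that is, the Grunsky matrix of $g_A$. This expression is holomorphic near $\{|\lambda|\le1\}$, so the series converges. Taking $A=B$ shows that $u_A\in\Hil$ and that $\|u_A\|$ increases with $A$. The remaining claims follow from $u_A=r^{L_0}u_{A/r}$ and the energy bound.

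(b) Compose the maps of $d-1$ small slits at distinct real points. The derivative of $(a_2,\dots,a_d)$ with respect to their capacities, at zero, is a Vandermonde matrix. Hence the attainable vectors $(b_2,\dots,b_d)$ fill an open set. The $V_d$-component of $G_g\Omega$ is polynomial in these variables, and its coefficients span $V_d$ by the Poincar\'e--Birkhoff--Witt theorem.

(c) Convergence in each $V_d$ follows from \eqref{eq:G}. By (a),
\[
\|u_{A\cup F_\tau}-u_A\|^2=\|u_A\|^2(e^{2\epsilon_1+\epsilon_2}-2e^{\epsilon_1}+1),
\]
where $\epsilon_1=\frac c2m_{\HH\setminus A}(F_\tau,A^\dagger)=O(\tau)$ and $\epsilon_2=\frac c2m_{\HH\setminus(A\cup A^\dagger)}(F_\tau,F_\tau^\dagger)=O(\tau^2)$. So the difference quotients are bounded, and they converge weakly.
\end{proof}

The next statement is the form in which we use the rationality of $V$. Let $x_0,o,o^*$ be distinct points of the Riemann sphere, let $w$ be a global coordinate, and let $\zeta$ be a local coordinate at $x_0$. For a rational vector field $v$ with no pole except at $x_0$, define an operator on $V$ by
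\begin{equation}\label{eq:bL}
\bL(v)=\Res_{\zeta=0}\,v(\zeta)\Big(T(\zeta)-\frac c{12}\Sch w(\zeta)\Big)d\zeta .
\end{equation}
For $K\ge2$, let $\W_K$ be the space of linear forms $\psi$ on $V$ such that $\psi\circ\bL(v)=0$ whenever $v$ vanishes to order $K$ at both $o$ and $o^*$.

\begin{proposition}\label{prop:rational}
The space $\W_K$ is finite-dimensional. Suppose that $v_0$ agrees to order $K$ with $\xi\partial_\xi$ at $o$ and with $\xi^*\partial_{\xi^*}$ at $o^*$, where $\xi,\xi^*$ are local coordinates at these points. Then $\psi\mapsto-\psi\circ\bL(v_0)$ is a diagonalizable endomorphism of $\W_K$, with eigenvalues in $\{0\}\cup[\frac1{20},\infty)$. Every $\psi$ in its kernel satisfies $\psi\circ\bL(v)=0$ for all $v$.
\end{proposition}
\begin{proof}
After conjugating by the change-of-coordinate automorphism of $V$ \cite{FB}, we may assume that $\zeta=w$. By the strong residue theorem, $\psi\in\W_K$ if and only if, for every $\mathsf v\in V$, the series $\psi(T(w)\mathsf v)\,dw^2$ is the expansion of a rational quadratic differential whose poles other than $x_0$ lie at $o,o^*$ and have order at most $K$. Every field of the vertex algebra $V$ is a combination of normally ordered products of derivatives of $T$. Hence each field has the same property, with a bound on the pole order that depends only on the field.

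Linear forms with this property make up Li's regular representation \cite{Li}. It is a weak $V\otimes V$-module, on which the two factors act by expansion at $o$ and at $o^*$. Every weak $V$-module is a direct sum of irreducible modules \cite{DLM}, and the irreducible modules are the highest weight modules $L(c,h)$ with \cite{Wang}
\[
h\in\{0,\tfrac1{40},\tfrac1{15},\tfrac18,\tfrac25,\tfrac{21}{40},\tfrac23,\tfrac75,\tfrac{13}8,3\}.
\]
Li's Peter--Weyl theorem therefore identifies the regular representation with $\bigoplus_hL(c,h)\otimes L(c,h)$. In particular, $\W_K$ has at most countable dimension. Being the full dual of a quotient of $V$, it is finite-dimensional.

The space $\W_K$ consists of the vectors killed by $L_j$ for all $j\ge K-1$, in both factors. By the residue theorem, $\psi\mapsto-\psi\circ\bL(v_0)$ is the sum of the two operators $L_0$, taken in the coordinates $\xi$ and $\xi^*$. These preserve $\W_K$ and are conjugate to the standard ones. So the sum is diagonalizable, with eigenvalues in $2h+\Z_{\ge0}$. The kernel is spanned by $\Omega\otimes\Omega$, for which $T$ has no pole at $o$ or $o^*$.
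\end{proof}

\section{Partition functions of planar polygons}\label{sec:planar}

\subsection{Convergence of cross-ratios}

\begin{proposition}\label{prop:cross}
Let $1\le q<4$. Let $A$ and $B$ be dyadic hulls of a dyadic polygon $D$ that lie on opposite sides of a crosscut. Then
\[
\lim_{N\to\infty}\frac{Z(D\setminus(A\cup B))\,Z(D)}{Z(D\setminus A)\,Z(D\setminus B)}=\exp\Big(\frac c2m_D(A,B)\Big).
\]
\end{proposition}
\begin{proof}
By \eqref{eq:open}, the ratio equals $\phi_{D\setminus B}(A)/\phi_D(A)$. Choose a closed arc $\alpha\subset\partial D$, with dyadic endpoints $a$ and $b$, that contains $A\cap\partial D$ in its interior and avoids $B$. Choose a dyadic polygon $D^+\supset D$ with $\partial D^+\cap\overline D=\alpha$. Let $\mathbf P$ be the Dobrushin measure in $D^+$ that is wired on $\alpha$. Conditioned on $A$ being open, it becomes the Dobrushin measure $\mathbf P^A$ in $D^+\setminus A$.

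Given the interface $\eta$, the unexplored edges on its wired side form a graph $D_\eta$ with wired boundary conditions. Thus, for a function $f\ge0$ supported on curves that stay away from $A$,
\begin{equation}\label{eq:RN}
\mathbf P[A\text{ open}]\;\mathbf E^A[f(\eta)]=\mathbf E\big[f(\eta)\,\phi_{D_\eta}(A)\big].
\end{equation}

Let $D'$ be either $D$ or $D\setminus B$. Then $\beta=\partial D'\setminus\alpha$ is a crosscut of $D^+$. Let $U^{\rm in}_\epsilon$ consist of the points of $\overline{D^+}$ within distance $\epsilon$ of $\{a,b\}$, together with the points of $D'$ within distance $\epsilon$ of $\beta$. Define $U^{\rm out}_\epsilon$ in the same way, with $D^+\setminus\overline{D'}$ in place of $D'$. Outside the $2\epsilon$-neighborhood of $\{a,b\}$, we have $D_\eta\subseteq D'$ if $\eta\subset U^{\rm in}_\epsilon$, and $D_\eta\supseteq D'$ if $\eta\subset U^{\rm out}_\epsilon$.

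Changing $D'$ within that neighborhood multiplies $\phi_{D'}(A)$ by $1+o_\epsilon(1)$, uniformly for large $N$. Indeed, by Bayes' formula, the factor is a ratio of the probabilities of opening the changed edges with and without conditioning on $A$. Lemma~\ref{lem:local} applies to it, at $a$ and then at $b$, with $p\to1$ as $\epsilon\to0$ by RSW. Monotonicity now gives
\[
\phi_{D_\eta}(A)\ge(1-o_\epsilon(1))\phi_{D'}(A)\ \text{ if }\eta\subset U_\epsilon^{\rm in},\qquad
\phi_{D_\eta}(A)\le(1+o_\epsilon(1))\phi_{D'}(A)\ \text{ if }\eta\subset U_\epsilon^{\rm out}.
\]

For each of the two sets, choose a bounded continuous $f\ge0$ that is supported on curves in the set and has positive expectation under $\SLE_\kappa$. By Theorems~\ref{thm:SLE} and~\ref{thm:restriction}, $\mathbf E^A[f]/\mathbf E[f]$ converges to an average of $\lambda\exp(\frac c2m_{D^+}(\eta,A))$ over such curves. As $\epsilon\to0$, $m_{D^+}(\eta,A)$ tends to $m_{D^+}(\beta,A)$, uniformly over these curves. Inserting the two bounds into \eqref{eq:RN}, we obtain
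\[
\lim_{N\to\infty}\frac{\phi_{D'}(A)}{\mathbf P[A\text{ open}]}=\lambda\exp\Big(\frac c2m_{D^+}(\beta,A)\Big).
\]
The constant $\lambda$ is the same for both choices of $D'$, and the two loop masses differ by $m_D(A,B)$. Dividing the two limits completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:planar}}

Consider the real vector space of sequences indexed by $N$, modulo the sequences that tend to zero. Let $R(D)$ be the class of $\log Z(ND)+\frac c2\log\det\Delta_D$. It is invariant under dyadic translations and under the symmetries of the square. Proposition~\ref{prop:cross} and \eqref{eq:det} give
\begin{equation}\label{eq:val}
R(D)-R(D\setminus A)=R(D\setminus B)-R(D\setminus(A\cup B)).
\end{equation}
So, for connected $A$, the left-hand side is unchanged when $D$ is replaced by a smaller polygon that agrees with $D$ near $A$.

For a rectangle with sides $x$ and $y$, \eqref{eq:val} says that the increments of $R$ in $x$ do not depend on $x$. Hence $R$ is affine in $x$, and likewise in $y$. After subtracting a linear combination of $|D|$, $|\partial D|$ and $\#_+(D)$, we may assume that $R$ vanishes on rectangles. Moving a side whose two corners are convex then does not change $R$. Such moves connect all L-shaped polygons with a given orientation. After subtracting a multiple of $\#_-(D)$, we may thus assume that $R$ vanishes on L-shaped polygons as well.

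A union of two rectangles stacked one on the other is a rectangle with at most two disjoint corner rectangles removed. By \eqref{eq:val}, $R$ vanishes on it. Now slice a general polygon horizontally through its reflex corners. This gives rectangles whose adjacency graph is a tree. If $A$ is a leaf, then $A$ has a neighborhood $D_0$ in $D$ that consists of two stacked rectangles, and $D_0\setminus A$ is a rectangle. So $R(D)=R(D\setminus A)$, and $R(D)=0$ by induction.

We have found sequences $a_N,b_N,\gamma_\pm(N)$ such that, for all $D$,
\[
\log Z(ND)=a_N|D|+b_N|\partial D|+\#_+(D)\gamma_+(N)+\#_-(D)\gamma_-(N)-\tfrac c2\log\det\Delta_D+o(1).
\]
Compare this formula for $(2N,D)$ and for $(N,2D)$, using \eqref{eq:chi}. The four geometric quantities are linearly independent as functions of $D$. We obtain \eqref{eq:gamma}, together with $a_{2N}=4a_N+o(1)$ and $b_{2N}=2b_N+o(1)$. Summing over dyadic scales gives $a_N=f_bN^2+o(1)$ and $b_N=f_sN+o(1)$. \qed

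\section{Partition functions with a conical point}\label{sec:cone}

From now on $q=3$, and $k\ge3$ is fixed. For a dyadic polygon $D$ around the tip, define
\[
M_N(D)=Z(ND)\,e^{-\Phi_N(D)}(\det\Delta_D)^{c/2}.
\]
We must show that $M_N(D)/M_N(D_k)\to1$ for admissible $D$, and find the growth rate of $M_N(D_k)$.

\subsection{Caps and subsequential limits}

The two quadrants adjacent to a ray $r_j$ form a half-plane. Give it coordinates $(x,y)$, with $x>0$ measured along $r_j$. If $D$ is admissible and $t>0$ is small, then $I=D\cap\{x=t\}$ is a single segment. We call $C=D\cap\{x>t\}$ a \emph{cap} of $D$. The caps cover $D\setminus\{o\}$, and every side of $D$ lies on the boundary of some cap, at positive distance from $I$. Hulls in a cap are always assumed to avoid $I$.

Let $\bar C$ be the mirror image of $C$ in $I$. Then $P=C\cup I\cup\bar C$ is a \emph{planar} polygon. Choose a conformal map $\zeta:P\to\HH$ that sends $C$ to $\DD\cap\HH$. It turns the reflection in $I$ into $\zeta\mapsto1/\bar\zeta$. We use $\zeta$ to identify hulls in $C$ with hulls in $\DD$. Put
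\[
E(A)=\tfrac c2\big(m_D(A,I)-m_P(A,I)\big).
\]
For dyadic data, Theorem~\ref{thm:planar} applied to $P$ and $P\setminus A$, together with \eqref{eq:det}, gives
\begin{equation}\label{eq:capmove}
\frac{M_N(D\setminus A)}{M_N(D)}=(1+o(1))\,e^{E(A)}\,\frac{Z(D\setminus A)\,Z(P)}{Z(D)\,Z(P\setminus A)} .
\end{equation}
The last fraction equals $\phi_D(A)/\phi_P(A)$. By Lemma~\ref{lem:local} with $\Lambda=C$, it lies between two positive constants, which do not change when the whole picture is dilated.

Cutting off the parts $\{x>\varrho\}$ of the $k$ caps, one after another, turns $D$ into $\varrho D_k$ when $\varrho$ is small. The same holds for $D_k$ itself. Hence $M_N(D)/M_N(D_k)$ is bounded away from $0$ and $\infty$. By a diagonal argument, every sequence of scales $N$ has a subsequence along which
\[
M(D):=\lim M_N(D)/M_N(D_k)\in(0,\infty)
\]
exists for all admissible dyadic $D$, and for all polygons obtained from them by removing a dyadic hull from a cap. We fix such a subsequence. The constants above being scale invariant, we have
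\begin{equation}\label{eq:harnack}
\sup_{i\in\Z}M(2^iD)/M(2^iD_k)<\infty .
\end{equation}

\begin{proposition}\label{prop:cap}
For every cap $C$ of an admissible dyadic polygon $D$, with $t$ dyadic, there is a unique real vector $\Psi\in\Hil$ such that
\begin{equation}\label{eq:cap}
M(D\setminus A)=M(D)\,e^{E(A)}\langle\Psi,u_A\rangle
\end{equation}
for all dyadic hulls $A$ in $C$. Moreover, $\|\Psi\|\le b(D)\,t^{-K_0}$, where $K_0$ is an absolute constant and $b(D)$ is locally bounded in $D$. The bound is unchanged when $D$ and $C$ are dilated together.
\end{proposition}
\begin{proof}
Let $C'=D\setminus\overline C$ be the part of $D$ that contains the tip. Given the Potts spins $\sigma$ on $I$, let $\mathbf z_A(\sigma)$ and $\mathbf z'(\sigma)$ be the partition functions of $C\setminus A$ and of $C'$. Each side carries the square root of the weights of the edges along $I$. The Euclidean inner product of two such vectors is, up to the factor $3$, the partition function of the surface obtained by gluing the two pieces along $I$. Set
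\[
\hat u_A=\frac{\|\mathbf z_\emptyset\|}{\langle\mathbf z_\emptyset,\mathbf z_A\rangle}\,\mathbf z_A,\qquad
\hat\Psi=\frac{\|\mathbf z_\emptyset\|}{\langle\mathbf z_\emptyset,\mathbf z'\rangle}\,\mathbf z' .
\]
Then $\langle\hat u_A,\hat u_B\rangle$ is the cross-ratio of Proposition~\ref{prop:cross} for $P$, $A$ and the mirror image of $B$. By Proposition~\ref{prop:coherent}(a), it converges to $\langle u_A,u_B\rangle$. Also, $\langle\hat\Psi,\hat u_A\rangle$ is the last fraction in \eqref{eq:capmove}. It suffices to prove that $\limsup\|\hat\Psi\|\le b(D)t^{-K_0}$. Indeed, the Cauchy--Schwarz inequality then shows that $u_A\mapsto\lim\langle\hat\Psi,\hat u_A\rangle$ extends to a linear form with the same bound. Its domain, the span of the $u_A$, is dense in $\Hil$ by Proposition~\ref{prop:coherent}(a) and (b).

Write $Z[\,\cdot\,|\,\cdot\,]$ for the partition function of two pieces glued along $I$, and $\bar C'$ for the mirror image of $C'$. Then
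\begin{equation}\label{eq:norm}
\|\hat\Psi\|^2=\frac{Z[C'|\bar C']\;Z[\bar C|C]}{Z[C'|C]\;Z[\bar C|\bar C']}.
\end{equation}
For a small $\varrho=\varrho(D)$, both $C'$ and $\bar C$ contain the region
\[
\mathcal N=\big\{\max(t/2-|y|/4,\,-\varrho)<x<t\big\},
\]
taken between the two sides of $D$ on which $I$ ends. This region avoids the tip, and it embeds in the cone because $k\ge3$. It can be crossed lengthwise using $O(\log(1/t))+O_D(1)$ rectangles of bounded aspect ratio, where the first implied constant is absolute. By RSW and FKG, its two wired sides are joined by an open path with probability $p\ge b(D)^{-1}t^{K_0}$.

Let $C''$ be $C'$ or $\bar C$. Opening all edges of $C''$ outside $\mathcal N$ turns $C''$ into $\mathcal N$ with a wired far side. By Lemma~\ref{lem:local}, the probability of this event depends on the piece glued across $I$ by a factor of at most $1/p$. So, by \eqref{eq:open}, $Z[C''|C]/Z[C''|\bar C']$ is within a factor $1/p$ of $Z[\mathcal N|C]/Z[\mathcal N|\bar C']$, for both choices of $C''$. Hence \eqref{eq:norm} is at most $p^{-2}$. The construction of $\mathcal N$ commutes with dilations.
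\end{proof}

By \eqref{eq:cap}, \eqref{eq:LW} and Proposition~\ref{prop:coherent}(c), $\log M$ is locally Lipschitz in the positions of the sides. We extend $M$ by continuity to non-dyadic polygons. Passing to weak limits of the bounded vectors $\Psi$ extends Proposition~\ref{prop:cap} to all admissible polygons, caps and polygonal hulls. By uniqueness, $\Psi$ depends weakly continuously on $D$.

\subsection{The stress-energy tensor}

Let $w$ map $D$ conformally onto $\HH$. We use $w$ to identify the double of $D$ with the Riemann sphere, and we let $o^*$ be the mirror image of $o$. For each cap, Schwarz reflection makes $\zeta\in\DD$ a chart of this sphere. If $z$ is the flat coordinate, then $\xi=z^{4/k}$ is a local coordinate at $o$, and dilations are generated by the vector field
\[
\mathsf e=z\partial_z=\tfrac4k\,\xi\partial_\xi .
\]

\begin{proposition}\label{prop:Q}
There is $K=K(k)$ with the following property. For every admissible $D$ there is a meromorphic quadratic differential $Q_D$ on the double, real on $\partial D$, whose only poles lie at $o$ and $o^*$ and have order at most $K$. It depends continuously on $D$. For every thin family of polygonal hulls in a cap,
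\begin{equation}\label{eq:Qvar}
\log\frac{M(D\setminus F_\tau)}{M(D)}=-\tau\int Q_D\,d\nu+o(\tau).
\end{equation}
Moreover,
\begin{equation}\label{eq:dil}
s\frac d{ds}\log M(sD)=-2\operatorname{Re}\Res_o(\mathsf e\,Q_{sD}).
\end{equation}
\end{proposition}
\begin{proof}
In the chart of a cap, define
\[
Q_D=\Big(\langle\Psi,T(\zeta)\Omega\rangle-\frac c{12}\Sch w(\zeta)\Big)d\zeta^2,\qquad|\zeta|<1 .
\]
This is holomorphic, also at the corners of $D$, and it is real for real $\zeta$. Formula \eqref{eq:Qvar} follows from \eqref{eq:cap}, \eqref{eq:LW} and Proposition~\ref{prop:coherent}(c). Applied to small squares, it shows that the boundary values of $Q_D$ do not depend on the cap. When two caps overlap, their intersection is connected and contains a boundary segment, so the two definitions agree on it. Thus $Q_D$ is holomorphic on the double minus $\{o,o^*\}$.

A point $z$ near $o$ lies in a cap with $t\asymp|z|$, at distance at least $t$ from $I$. Schwarz's lemma gives $|\zeta'(z)|/(1-|\zeta(z)|^2)\le1/t$. The Schwarzian derivatives of the univalent maps $\zeta$ and $w$ with respect to $z$ are $O(t^{-2})$. By \eqref{eq:Tnorm} and Proposition~\ref{prop:cap}, $Q_D/dz^2=O(|z|^{-K_0-2})$. So the singularity at $o$ is a pole whose order is bounded in terms of $k$.

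Parametrize $\partial D$ counterclockwise by arc length $l$, with unit tangent $\dot z$. By \eqref{eq:Qvar}, $\log M$ has one-sided partial derivatives in the positions of the sides. These are continuous, so $\log M$ is $C^1$. An outward displacement $\delta n$ of the sides changes it, to first order, by
\[
\frac1\pi\int_{\partial D}\frac{Q_D}{dz^2}\,\dot z^2\,\delta n\,dl .
\]
For a dilation, $\delta n=-\operatorname{Im}(z\bar{\dot z})$. Since $(Q_D/dz^2)\dot z^2$ is real, the integral equals $-\pi^{-1}\operatorname{Im}\oint_{\partial D}\mathsf e\,Q_D$. At a corner $z_*$ the integrand is $O(|z-z_*|^{-2/3})$, so the contour can be shrunk to $o$. This gives \eqref{eq:dil}.
\end{proof}

\subsection{Reduction to a finite set of exponents}

Fix an admissible $D$ and a boundary point $x_0$ that is neither a corner nor on a ray. Fix a cap $C$ with $x_0$ on its boundary, away from $I$, and normalize $\zeta(x_0)=0$. Let $\Psi_s$ be the vector of Proposition~\ref{prop:cap} for $(sD,sC)$, in the coordinate $\zeta(\cdot/s)$. Put $\psi_s=M(sD)\langle\Psi_s,\cdot\,\rangle$. For every polygonal hull $A$ in $C$, we then have
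\begin{equation}\label{eq:psi}
M\big(s(D\setminus A)\big)=e^{E(A)}\psi_s(u_A).
\end{equation}
Define $\bL(v)$ and $\W_K$ as in \eqref{eq:bL}, using the points $x_0,o,o^*$ of the double of $D$. Let $v_0$ be a rational vector field, with its only pole at $x_0$, that agrees to order $K$ with $\xi\partial_\xi$ at $o$ and with the mirror image of this field at $o^*$.

\begin{proposition}\label{prop:ODE}
The restriction of $\psi_s$ to $V$ belongs to $\W_K$ and satisfies
\[
s\frac{d}{ds}\psi_s=\frac4k\,\psi_s\circ\bL(v_0).
\]
Consequently, there is a finite set $\Theta\subset\{0\}\cup[\frac1{20},\infty)$, independent of the subsequence, such that
\begin{equation}\label{eq:expansion}
\psi_s=\sum_{\theta\in\Theta}s^{-4\theta/k}\,\psi^{(\theta)},\qquad \psi^{(\theta)}\circ\bL(v_0)=-\theta\,\psi^{(\theta)} .
\end{equation}
\end{proposition}
\begin{proof}
Let $A$ be a small polygonal hull near $x_0$, contained in a compact subset of $\{|\zeta|<r\}$. Then $D\setminus A$ is admissible. Let $w_A$ map it conformally onto $\HH$, and write $Q$ for $Q_{s(D\setminus A)}$ transported back by the dilation.

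Take a real $x$ with $r<|x|<1$ that is not a corner, and let $F_\tau$ be small squares with profile $\delta_x$. We differentiate $\log M(s(D\setminus(A\cup F_\tau)))$ at $\tau=0$ in two ways. By \eqref{eq:Qvar}, the derivative is $-Q(x)$. By \eqref{eq:psi}, Proposition~\ref{prop:coherent}(c), and \eqref{eq:LW} applied to $D\setminus A$ and $P\setminus A$, it is
\[
-\frac{\psi_s(T(x)u_A)}{\psi_s(u_A)}+\frac c{12}\Sch g_A(x)+\frac c{12}\big(\Sch w_A(x)-\Sch g_A(x)\big).
\]
By analytic continuation, on the annulus $r<|\zeta|<1$,
\[
\psi_s\Big(\big(T(\zeta)-\tfrac c{12}\Sch w(\zeta)\big)u_A\Big)d\zeta^2=\psi_s(u_A)\Big(Q+\frac c{12}(\Sch w_A-\Sch w)\,d\zeta^2\Big).
\]
The differential $(\Sch w_A-\Sch w)\,d\zeta^2$ is the Schwarzian derivative of $w_A$ with respect to $w$. It is holomorphic on the whole double outside $\{|\zeta|\le r\}$. Multiply the identity by a rational vector field $v$ with its only pole at $x_0$, and integrate over a circle in the annulus. Moving the contour outward gives
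\begin{equation}\label{eq:ward}
\psi_s(\bL(v)u_A)=-\psi_s(u_A)\big(\Res_o+\Res_{o^*}\big)(vQ).
\end{equation}

If $v$ vanishes to order $K$ at $o$ and $o^*$, the right-hand side of \eqref{eq:ward} is zero. For $v=v_0$, the two residues are complex conjugates. So \eqref{eq:ward}, \eqref{eq:dil} and \eqref{eq:psi} give
\[
\psi_{s_2}(u_A)-\psi_{s_1}(u_A)=\frac4k\int_{s_1}^{s_2}\psi_s(\bL(v_0)u_A)\,\frac{ds}s .
\]
Both conclusions are linear in $u_A$. By Proposition~\ref{prop:coherent}(a) and the energy bound, they extend by continuity to all small hulls $A$. Replace $A$ by $\lambda A$ and compare coefficients of $\lambda^d$. By Proposition~\ref{prop:coherent}(b), both conclusions then hold with any vector of $V$ in place of $u_A$.

This proves the first assertion. The expansion \eqref{eq:expansion} follows from Proposition~\ref{prop:rational}, with $\Theta$ the set of eigenvalues on $\W_K$.
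\end{proof}

\subsection{Proof of Theorem~\ref{thm:cone}}

\emph{Step 1: the exponent exists and is quantized.} Put $\Delta_k=\frac c{12}(\frac k4-\frac4k)$ and $Y_j=2^{j\Delta_k}M_{2^j}(D_k)$. The quantities $M_{2^iN}(D_k)$ and $M_N(2^iD_k)$ involve the same partition function. By \eqref{eq:gamma} and \eqref{eq:chi}, their ratio tends to $2^{-i\Delta_k}$. Hence, along any subsequence $N=2^j$ that defines a limit $M$,
\begin{equation}\label{eq:Y}
Y_{j+i}/Y_j\longrightarrow M(2^iD_k)\qquad(i\in\Z).
\end{equation}
Apply Proposition~\ref{prop:ODE} to $D=D_k$, and evaluate \eqref{eq:expansion} at $\Omega$. The sequence $i\mapsto M(2^iD_k)$ then satisfies the linear recurrence with characteristic polynomial
\[
\prod_{\theta\in\Theta}\big(X-2^{-4\theta/k}\big)=\sum_ip_iX^i .
\]
This polynomial is the same for all subsequences. Therefore $\sum_ip_iY_{j+i}=\epsilon_jY_j$ with $\epsilon_j\to0$.

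So $(Y_j)$ is a positive solution of a linear recurrence whose coefficients converge, and the roots of the limiting polynomial have distinct moduli. By Poincar\'e's theorem \cite[Section 8.2]{Ela}, $Y_{j+1}/Y_j$ converges to one of the roots. Writing this root as $2^{-\delta_k}$, we conclude that
\begin{equation}\label{eq:delta}
\lim_{N\to\infty}\frac{\log M_N(D_k)}{\log N}=-\Delta_k-\delta_k,\qquad \delta_k\in\{0\}\cup\Big[\frac1{5k},\infty\Big).
\end{equation}
For $k=4$, Theorem~\ref{thm:planar} gives $\delta_4=0$.

\medskip
\emph{Step 2: convexity in the angle.} Fix the spin $\sigma_o$ at the tip. Let $\mathsf A_{\sigma_o}$ be the corner transfer matrix of one $N\times N$ quadrant. Its entries are the partition functions of the quadrant given the spins on its two rays, with the square roots of the weights of the edges on the rays. Summing first over the spins off the diagonal of the quadrant shows that $\mathsf A_{\sigma_o}=\mathsf B\mathsf B^{\mathsf t}$ for a real matrix $\mathsf B$. Hence
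\[
Z(ND_k)=3\sum_{\sigma_o}\Tr\mathsf A_{\sigma_o}^k
\]
is a sum of $k$-th powers of nonnegative numbers, and it is log-convex in $k$. Since $\Phi_N(D_k)$ is linear in $k$, the limit in \eqref{eq:delta} is convex in $k$. For $k\ge4$ this means that
\[
\delta_{k-1}+\delta_{k+1}\le2\delta_k+2\Delta_k-\Delta_{k-1}-\Delta_{k+1}=2\delta_k+\frac{8}{15k(k^2-1)} .
\]
The last term is smaller than $\frac1{5(k+1)}$. By \eqref{eq:delta}, $\delta_k=0$ therefore forces $\delta_{k-1}=\delta_{k+1}=0$. By induction from $k=4$, we have $\delta_k=0$ for all $k\ge3$. So $\gamma^{(k)}(N):=\log M_N(D_k)$ has the stated asymptotics.

\medskip
\emph{Step 3: dependence on the shape.} Let $M$ be any subsequential limit. Since $\delta_k=0$, \eqref{eq:Y} gives $M(2^iD_k)=1$ for all $i\in\Z$. Let $D$ be admissible and dyadic. By \eqref{eq:harnack} and the scale-invariant bound on $\|\Psi_s\|$, the forms $\psi_{2^i}$ are bounded as $i\to-\infty$. Hence only $\theta=0$ contributes to \eqref{eq:expansion}.

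By Proposition~\ref{prop:rational}, $\psi_1\circ\bL(v)=0$ for all $v$. Then \eqref{eq:ward} with $A=\emptyset$ shows that $Q_D$ has no poles. A holomorphic quadratic differential on the sphere vanishes, so $Q_D=0$. By continuity, this holds for every admissible $D$.

By \eqref{eq:Qvar}, $M$ does not change when a boundary segment is pushed continuously through admissible polygons. A hull inside an open quadrant can be removed by such pushes, one small square at a time. In this way any admissible polygon is connected to a thin neighborhood of its $k$ radial segments, and from there to a union of $k$ rectangles around $o$. Moving the $k$ sides of the latter leads to $D_k$. Thus $M\equiv1$ on admissible polygons. As the subsequence was arbitrary, $M_N(D)/M_N(D_k)\to1$. \qed

\section{Entanglement entropy of the Potts chain}\label{sec:entropy}

\subsection{Reduction to a branched cover}

Let $\Sigma$ be the cylinder $\Z^2/(\mathsf N,\mathsf N)\Z$, truncated with free boundary conditions $m$ diagonals above and below the main diagonal. Identify the sites of the chain with the vertices of the main diagonal. Let $\Sigma_n$ be the $n$-sheeted cyclic cover of $\Sigma$ cut along the $\ell$ given sites. It is branched over the two faces at the ends of the cut.

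\begin{lemma}\label{lem:replica}
We have $\Tr\rho_{\ell,\mathsf N}^{\,n}=\lim_{m\to\infty}Z(\Sigma_n)/Z(\Sigma)^n$.
\end{lemma}
\begin{proof}
This is the standard replica identity \cite{CC}, once we know that $H$ commutes with the diagonal-to-diagonal transfer matrix. That fact is classical, and we recall a direct check. Interlace the spins $\sigma,\sigma'$ of two consecutive diagonals into one cyclic sequence $(s_i)$. The transfer matrix is $\mathsf T(\sigma,\sigma')=\prod_iW(s_i,s_{i+1})$, where $W(s,s')=1+\sqrt3\,\mathbf 1\{s=s'\}$. The quantity $(H\mathsf T-\mathsf TH)(\sigma,\sigma')/\mathsf T(\sigma,\sigma')$ is the alternating sum over $i$ of
\[
\frac{\sum_sW(s_{i-1},s)W(s,s_{i+1})}{W(s_{i-1},s_i)W(s_i,s_{i+1})}-3\,\mathbf 1\{s_{i-1}=s_{i+1}\}.
\]
This expression equals $3+2\sqrt3$, $\frac{3+2\sqrt3}{1+\sqrt3}$ or $\frac{2\sqrt3}{1+\sqrt3}-3$, according as $s_i$ agrees with $0$, $1$ or $2$ of its neighbors. These three numbers are in arithmetic progression, so the alternating sum telescopes to zero.

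The positive ground state of $H$ is therefore the Perron eigenvector of both $\mathsf T$ and $\mathsf T^{\mathsf t}$. Up to normalization, it is the limit as $m\to\infty$ of the partition function of either half of $\Sigma$, given the spins on the main diagonal. Expanding the trace glues these halves into $\Sigma_n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}

Here $\asymp$ denotes equality up to positive factors that depend only on $n$. Move each branch point from its face to an adjacent vertex of the main diagonal. This changes a bounded number of edges and vertices of $\Sigma_n$, and so it changes $Z(\Sigma_n)$ by a bounded factor.

Let $r\in(\ell/20,\ell/10]$ be a power of $2$. Consider the two boxes of radius $r$ centered at the branch points. Let $X$ consist of the boundary edges of these boxes and of a staircase path that joins them along the cut. Let $\tilde X$ be its preimage in $\Sigma_n$, which is connected.

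Removing $\tilde X$ cuts $\Sigma_n$ into two copies of $rD_{4n}$ and $n$ copies of the part of $\Sigma$ outside the boxes and the path. When $\tilde X$ is open, all these pieces have wired boundary conditions along it. Comparing with the same decomposition for $n=1$ gives
\begin{equation}\label{eq:dumbbell}
\frac{Z(\Sigma_n)}{Z(\Sigma)^n}\asymp\Big(\frac{Z(rD_{4n})}{Z(rD_4)^n}\Big)^2\;\frac{\phi_\Sigma[X\text{ open}]^n}{\phi_{\Sigma_n}[\tilde X\text{ open}]},
\end{equation}
where $\phi_\Sigma$ and $\phi_{\Sigma_n}$ are the FK measures.

Split $X$ into a bounded number of pieces of diameter at most $r/10$. Compute both probabilities by opening the pieces in a fixed order, and in $\Sigma_n$ open the $n$ lifts of each piece one after another. The box of radius $r/2$ around a piece avoids the branch points, so it lifts to $n$ disjoint boxes. In each of them, the edges that are already open are the lifts of those already open in $\Sigma$. By Lemma~\ref{lem:local} and RSW, each conditional probability in $\Sigma_n$ is comparable to the corresponding one in $\Sigma$. The last fraction in \eqref{eq:dumbbell} is therefore bounded above and below, uniformly in $\ell$, $\mathsf N\ge2\ell$ and large $m$.

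Finally, $\Phi_r(D_{4n})=n\Phi_r(D_4)$. Lemma~\ref{lem:replica} and Theorems~\ref{thm:planar} and~\ref{thm:cone} now give
\[
\log\Tr\rho_{\ell,\mathsf N}^{\,n}=2\gamma^{(4n)}(r)+O(1)=-\frac c6\Big(n-\frac1n\Big)\log\ell+o(\log\ell).
\]
Dividing by $1-n$ completes the proof. \qed

\end{document}
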